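\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}

\newcommand{\F}{{\mathbb F}}
\newcommand{\e}{\varepsilon}
\newcommand{\g}{\gamma}
\newcommand{\f}{\varphi}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\df}{\stackrel{\mathrm{def}}{=}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\spn}{\operatorname{span}}
\newcommand{\const}{\operatorname{const}}
\newcommand{\bl}{\blacksquare}

\newtheorem{thm}{\hspace{\parindent}Theorem}[section]
\newtheorem{lem}[thm]{\hspace{\parindent}Lemma}

\begin{document}

\title[Operators without invariant subspaces]
{Operators without invariant subspaces on Banach spaces isomorphic to their squares}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\footnotesize

\noindent
{\bf Abstract.}
We prove that every separable infinite-dimensional Banach space, real or complex, that is isomorphic to its square carries a quasinilpotent operator without nontrivial closed invariant subspaces. The same is true for every separable space that contains such a space as a complemented subspace. More generally, it suffices that the separable space $X$ satisfy $X\cong X\oplus Y$, where $Y\cong Y\oplus Z$ and $\dim Z=\infty$. Nothing is assumed about bases, approximation properties, or reflexivity. In particular, the result applies to Tsirelson's space and to the Kalton--Peck spaces.

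\medskip

\noindent
{\bf R\'esum\'e.}
{\bf Op\'erateurs sans sous-espace invariant sur les espaces de Banach isomorphes \`a leur carr\'e.}
Tout espace de Banach s\'eparable de dimension infinie, r\'eel ou complexe, isomorphe \`a son carr\'e poss\`ede un op\'erateur quasinilpotent sans sous-espace ferm\'e invariant non trivial. Il en va de m\^eme de tout espace s\'eparable qui contient un tel espace comme sous-espace compl\'ement\'e. Ceci s'applique notamment \`a l'espace de Tsirelson et aux espaces de Kalton--Peck.

\normalsize

\medskip

\begin{center}
{\bf\large Version fran\c caise abr\'eg\'ee}
\end{center}

\medskip

Un op\'erateur born\'e sur un espace de Banach $X$ est dit transitif si ses seuls sous-espaces ferm\'es invariants sont $\{0\}$ et $X$. Il en existe sur $\ell^1$ et sur $c_0$ d'apr\`es Read, et sur $\ell^2$ d'apr\`es \cite{C}. En revanche, l'espace d'Argyros et Haydon n'en poss\`ede aucun.

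Nous donnons une condition suffisante qui ne porte que sur les d\'ecompositions de l'espace en somme directe: si $X$ est s\'eparable et si
$$
X\cong X\oplus Y,\qquad Y\cong Y\oplus Z,\qquad\dim Z=\infty,
$$
alors $X$ poss\`ede un op\'erateur transitif quasinilpotent $T$. Le premier isomorphisme permet de reproduire une matrice nilpotente autant de fois que l'on veut. Le second fournit un op\'erateur born\'e qui envoie chaque copie sur la suivante. Gr\^ace \`a lui, les termes d'erreur de la construction forment, \`a des termes sommables pr\`es, une s\'erie t\'elescopique. Aucune hypoth\`ese d'inconditionnalit\'e n'est donc n\'ecessaire.

\begin{center}
------------------------------
\end{center}

\section{\bf Introduction}

\medskip

This note is concerned with the question of which Banach spaces carry a {\it transitive} operator, i.e., a bounded linear operator whose only closed invariant subspaces are $\{0\}$ and the whole space. Such a space must be separable. The first examples were constructed by Enflo \cite{E} and Read \cite{R1}. Read then found transitive operators on $\ell^1$ \cite{R2}, on $c_0$ and some other spaces with separable dual \cite{R3}, and a quasinilpotent one on $\ell^1$ \cite{R4}. A general form of his method was developed by Grivaux and Roginskaya \cite{GR}. All these examples act on nonreflexive spaces.

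In the opposite direction, Argyros and Haydon \cite{AH} constructed a separable infinite-dimensional space on which every operator is a compact perturbation of a scalar, and so no operator is transitive. A reflexive space without transitive operators was constructed in \cite{AM}. Thus some hypothesis on the space is needed.

Very recently a transitive operator on $\ell^2$ was found in \cite{C}; see \cite{T} for an exposition. Quasinilpotent examples on real and complex Hilbert spaces were given by Badea \cite{B}, and on reflexive $L^p$ spaces in \cite{Q}. The Hilbert space argument depends on the geometry of the norm: it selects an operator on each of a growing number of orthogonal summands and uses the fact that the direct sum of these operators stays bounded.

The classical spaces have a much weaker feature in common: they are isomorphic to their squares. We show that this property alone implies the existence of a transitive operator. A space $X$ with $X\cong X\oplus X$ splits into any finite number of copies of itself, but the hypothesis gives no uniform bound for the corresponding projections, and $X$ need not have a basis or the approximation property.

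As in \cite{C} and \cite{B}, our operator is a limit of nilpotent operators, obtained by joining copies of a cyclic nilpotent matrix into a single chain by small perturbations. The use of compactness to select finitely many polynomials at each step goes back to the constructions of Enflo and Read. What replaces the geometry of the norm is a shift from each copy of the matrix to the next. It turns the errors made at different steps into a telescoping series, see \eqref{tel}. The proof of the main theorem does not use any result of the papers quoted above.

Throughout the note the scalar field $\F$ is ${\mathbb R}$ or ${\mathbb C}$, operators are bounded and linear, and $\cong$ stands for linear isomorphism. If $\chi$ is a functional, $T$ an operator, and $b$ a vector, then $\chi T$ is the composition of $\chi$ and $T$, and $\chi\otimes b$ is the operator $x\mapsto\chi(x)b$.

\medskip

\section{\bf Main results}

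\medskip

\begin{thm}
\label{main}
Let $X$ be a separable Banach space. Suppose that there are Banach spaces $Y$ and $Z$ such that
$$
X\cong X\oplus Y,\qquad Y\cong Y\oplus Z,\qquad\dim Z=\infty.
$$
Then there is a quasinilpotent transitive operator on $X$.
\end{thm}

If $Y\cong Y\oplus Y$ and $Y$ is complemented in $X$, then $X\cong X\oplus Y$. Taking $Z=Y$, we arrive at the result announced in the title.

\begin{thm}
\label{sq}
If a separable Banach space $X$ has a nonzero complemented subspace isomorphic to its square, then there is a quasinilpotent transitive operator on $X$. In particular, this is so for every nonzero separable Banach space isomorphic to its square.
\end{thm}

Here are some special cases.

\begin{thm}
\label{ex}
There is a quasinilpotent transitive operator on every separable Banach space that contains a complemented copy of one of the following spaces:

{\em(i)} a nonzero space $Y$ such that $Y\cong Y^n$ for some $n\ge2$;

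{\em(ii)} a space with an unconditional basis that is equivalent to all its infinite subsequences;

{\em(iii)} Tsirelson's space or its dual;

{\em(iv)} the Kalton--Peck space $Z_p$, $1<p<\infty$.
\end{thm}

Indeed, in case (i) the space $Y^{n-1}$ is isomorphic to its square and to a complemented subspace of $Y$. This covers Gowers' space \cite{G}, which is isomorphic to its cube but not to its square. The spaces in (ii)--(iv) are isomorphic to their squares, as one sees by separating the odd and the even coordinates; see \cite{CS} for (iii) and \cite{KP} for the definition of $Z_p$. Note that $Z_p$ is reflexive and has no infinite-dimensional complemented subspace with an unconditional basis \cite{KP}.

We do not know whether the single assumption $X\cong X\oplus Y$ with $\dim Y=\infty$ is sufficient in Theorem \ref{main}.

Let us express the hypotheses of Theorem \ref{main} in terms of operators. An isomorphism $X\cong X\oplus Y$ gives operators $U,U'$ on $X$, $V:Y\to X$, and $W:X\to Y$ with $U'U=I$, $WV=I$, $WU=0$, and $U'V=0$. Put $V_j=U^jV$ and $W_j=W(U')^j$. An isomorphism $Y\cong Y\oplus Z$ gives operators $S,L$ on $Y$ with $LS=I$ and $\ker L\cong Z$. So it is enough to prove the following theorem.

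\begin{thm}
\label{op}
Let $X$ be a separable Banach space and let $Y$ be a Banach space. Suppose that operators $V_j:Y\to X$ and $W_j:X\to Y$, $j\ge0$, and operators $S,L$ on $Y$ satisfy
$$
W_iV_j=\delta_{ij}I,\qquad LS=I,\qquad\dim\ker L=\infty.
$$
Then there is a quasinilpotent transitive operator on $X$.
\end{thm}

No bound on $\|V_j\|$ or $\|W_j\|$ is assumed. Multiplying $S$ and dividing $L$ by a large number, we may suppose that
$$
\|L\|\le1/4.
$$
We begin with a sequence of projections. It is fixed once and for all, before the operator is constructed. The norms of these projections may grow arbitrarily fast.

\begin{lem}
\label{proj}
There exist finite rank projections $P_n$ on $X$, $n\ge0$, with $d_n\df\rank P_n$ and $d_0=1$, unit vectors $z_n\in\ker L$, and functionals $\psi_n\in Y^*$, $n\ge1$, with
$$
\psi_n(z_n)=1,\qquad\psi_nS=0,\qquad\sup_n\|\psi_n\|<\infty,
$$
that have the following properties. For $n\ge1$ and $d=d_{n-1}$, put
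$$
I_n\df\big\{(j,m):~0\le j<d,~0\le m\le n\big\}\cup\big\{(j,0):~d\le j<d+(n+1)d^2\big\},
$$
$$
b^n_{j,m}\df V_jS^mz_n,\qquad\f^n_{j,m}\df\psi_nL^mW_j,\qquad
R_n\df\sum_{(j,m)\in I_n}\f^n_{j,m}\otimes b^n_{j,m}.
$$
Then

{\em(P1)} $P_{n-1}$, $R_n$, and $G_n\df P_n-P_{n-1}-R_n$ are projections whose pairwise products vanish;

{\em(P2)} $P_n$ and $R_n$ commute with $V_iW_j$ for $i,j<d_{n-1}$;

{\em(P3)} for every $h\in X$ there is $h'\in P_nX$ such that $\|h'\|\le2\|h\|$ and $(P_{n-1}+R_n)(h-h')=0$;

{\em(P4)} $\bigcup_nP_nX$ is dense in $X$ and $\bigcap_n\ker P_n=\{0\}$.
\end{lem}

{\bf Proof.} We use two elementary facts.

First, if $Z'$ is an infinite-dimensional subspace and $F$ is a finite-dimensional subspace of a normed space, then $\dist(z,F)\ge1/5$ for some unit vector $z\in Z'$. Otherwise, a sequence of unit vectors of $Z'$ with mutual distances at least $1/2$ would produce a bounded sequence in $F$ with mutual distances at least $1/10$.

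Second, given finite-dimensional spaces $E$ of vectors and $E'$ of continuous functionals, there is a finite rank projection $P$ that fixes them, i.e., $Ph=h$ for $h\in E$ and $\chi P=\chi$ for $\chi\in E'$. To see this, enlarge $E'$ so that it separates the points of $E$, and then enlarge $E$ to a complement of the common kernel of $E'$.

Fix a dense sequence in $X$ and a sequence in $X^*$ that separates points. Let $P_0$ be any projection of rank one. Suppose that $P_{n-1}$ has been chosen, and let $d=d_{n-1}$. Apply the first fact to
$$
Z'=\big\{z\in\ker L:~P_{n-1}V_jS^mz=0,~(j,m)\in I_n\big\},\qquad
F=\sum_{(j,m)\in I_n}(I-SL)L^mW_jP_{n-1}X.
$$
We get a unit vector $z_n\in Z'$ and $\psi\in Y^*$ with $\psi|F=0$, $\psi(z_n)=1$, and $\|\psi\|\le5$. Put $\psi_n=\psi(I-SL)$. Since $Lz_n=0$ and $\psi_nS=0$, the vectors $b^n_{j,m}$ and the functionals $\f^n_{j,m}$ are biorthogonal. Thus $R_n$ is a projection. It commutes with $V_iW_j$ for $i,j<d$, and $P_{n-1}R_n=R_nP_{n-1}=0$.

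The projection $P_{n-1}+R_n$ has finite rank. The closure of the image of the unit ball under this projection is a compact subset of the image of the open ball of radius $2$, which is convex and open in the range. So it lies in the convex hull of the images of finitely many vectors of norm at most $2$. Let $E$ be spanned by these vectors, the range of $P_{n-1}+R_n$, and the $n$th vector of the dense sequence. Let $E'$ be spanned by the range of $(P_{n-1}+R_n)^*$ and the $n$th functional of the separating sequence.

Consider the projection $\Delta=I-\sum_{j<d}V_jW_j$. Choose a finite rank projection $P'$ on $Y$ that fixes the vectors $W_jh$ and the functionals $\chi V_j$, where $h\in E$, $\chi\in E'$, $j<d$. Choose a finite rank projection $P''$ on $\Delta X$ that fixes the vectors $\Delta h$ and the functionals $\chi|\Delta X$. Then
$$
P_n\df\sum_{j<d}V_jP'W_j+P''\Delta
$$
is a finite rank projection that fixes $E$ and $E'$ and commutes with $V_iW_j$ for $i,j<d$. Properties (P1)--(P4) follow. $\bl$

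\medskip

{\bf Proof of Theorem \ref{op}.} Put $Q_n\df P_n-P_{n-1}=R_n+G_n$. We construct by induction operators $T_n$, functionals $\chi_j$, and scalars $\tau_{ij}$. At the $n$th step the $\chi_j$ and $\tau_{ij}$ are defined for $i,j<d_n$, and they are not changed afterwards. With the notation
$$
A_n\df\sum_{i,j<d_n}\tau_{ij}V_iW_j,\qquad A_{-1}\df0,
$$
the following conditions will hold:

\medskip

(T1) $T_n$ commutes with $P_n$, and $T_n|P_nX$ is nilpotent and has a cyclic vector;

(T2) the $\chi_j$, $j<d_n$, form a basis of $P_n^*X^*$, and $\chi_iT_n=\sum_{j<d_n}\tau_{ij}\chi_j$ for $i<d_n$;

(T3) $T_n=A_n$ on $R_{n+1}X$ and on $\ker P_{n+1}$, while $T_n=A_{n-1}$ on $G_{n+1}X$.

\medskip

\noindent
By (T1), (T3), and (P2), each summand in
$$
X=P_nX\oplus R_{n+1}X\oplus G_{n+1}X\oplus\ker P_{n+1}
$$
is invariant under $T_n$. The matrix $(\tau_{ij})_{i,j<d_n}$ is nilpotent by (T1) and (T2). Hence $A_n^{d_n}=0$ and $T_n^{d_n}=0$.

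We start with $T_0=0$, $\tau_{00}=0$, and any nonzero $\chi_0\in P_0^*X^*$. The $n$th step consists of two small perturbations and also produces two finite sets of polynomials $\cP_n,\cQ_n\subset z\F[z]$.

Let $n\ge1$, suppose that the previous steps have been made, and write $d=d_{n-1}$, $D=d_n-d_{n-1}$. Put
$$
c^n_j\df2^{-n}\sum_{m=0}^nb^n_{j,m},\quad j<d,\qquad
C_n\df\sum_{j<d}\chi_j\otimes c^n_j,\qquad\Pi_n\df Q_n+C_n,
$$
and set $c^n_j=0$ for $j\ge d$. Since $C_n=Q_nC_nP_{n-1}$, the operator $\Pi_n$ is a projection onto $Q_nX$, and
$$
\ker\Pi_n=(I-C_n)P_{n-1}X\oplus\ker P_n.
$$
By (T3), $T_{n-1}c^n_j=\sum_{i<d}\tau_{ij}c^n_i$ for $j<d$. Together with (T2) this gives $T_{n-1}C_n=C_nT_{n-1}$. Therefore
\begin{equation}
\label{com}
T_{n-1}\Pi_n=\Pi_nT_{n-1}.
\end{equation}

\medskip

{\it The first perturbation.} The space $Q_nX$ is the direct sum of the spaces
$$
B_m\df\spn\{b^n_{j,m}:~j<d\},\quad0\le m\le n,
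$$
the space $G_nX$, and the span of the $(n+1)d^2$ vectors $b^n_{j,0}$ with $(j,0)\in I_n$ and $j\ge d$. We call these last vectors {\it spacers}. They are annihilated by $T_{n-1}$. The spaces $B_m$ and $G_nX$ are invariant under the nilpotent operator $T_{n-1}$. In each of them we choose an ordered basis such that $T_{n-1}$ maps every basis vector into the span of the subsequent ones.

Now list the bases of $B_0,B_1,\dots,B_n$ in this order, insert $d$ spacers after each of these $(n+1)d$ vectors, and append the basis of $G_nX$. We obtain a basis $e_1,\dots,e_D$ of $Q_nX$. Let $e_1^*,\dots,e_D^*$ be its coordinate functionals. Define $N$ on $Q_nX$ by $Ne_i=e_{i+1}$ for $i<D$ and $Ne_D=0$, and put
$$
T_n'\df T_{n-1}+\e_nN\Pi_n,
$$
where $\e_n>0$ is small. The matrix of $T_n'|Q_nX$ is strictly lower triangular, and for small $\e_n$ all entries immediately below the diagonal are nonzero. Hence, if the first nonzero coordinate of $v\in Q_nX$ has index $i$, then
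\begin{equation}
\label{K}
\big\{p(T_n')v:~p\in z^d\F[z]\big\}=K(v)\df\spn\{e_l:~l\ge i+d\}.
\end{equation}
On the invariant subspace $\ker\Pi_n$ the operator $T_n'$ agrees with $T_{n-1}$, and $T_{n-1}^d=0$. Thus
\begin{equation}
\label{kill}
p(T_n')=p(T_n')\Pi_n,\qquad p\in z^d\F[z].
\end{equation}

Consider the compact set
$$
\Omega_n\df\Big\{v\in Q_nX:~\|v\|\le\|\Pi_n\|,~\max_{k<d}|\f^n_{k,n}(v)|\ge4^{-n}\Big\}.
$$
We say that $w$ is a {\it target} for $v\in\Omega_n$ in each of the following three cases:

\medskip

(a) $w\in G_nX$ and $\|w\|\le\|G_n\|$;

(b) $w=\sum_{m=1}^n\f^n_{k,m-1}(v)\,b^n_{j,m}$ for some $j,k<d$;

(c) $w=q(T_{n-1})v$ for some $q\in\cQ_1\cup\dots\cup\cQ_{n-1}$.

\medskip

Every target for $v$ belongs to $K(v)$. Indeed, $v$ has a nonzero component in $B_n$. Let $m_0$ be the least $m$ for which $v$ has a nonzero component in $B_m$. Because of the spacers, $K(v)$ contains $G_nX$ and all $B_m$ with $m>m_0$. This settles (a) and (b). Next, $T_{n-1}$ annihilates the spacers, preserves $G_nX$, and maps each basis vector $e_l\in B_m$ into $\spn\{e_r:~r>l+d\}$. Thus $T_{n-1}v\in K(v)$. Since $K(v)$ is invariant under $T_{n-1}$ and $q(0)=0$, this settles (c).

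The pairs $(v,w)$, where $v\in\Omega_n$ and $w$ is a target for $v$, form a compact set. By \eqref{K}, there is a finite set $\cP_n\subset z^d\F[z]$ such that for every such pair,
\begin{equation}
\label{P}
\|p(T_n')v-w\|<2^{-n}\quad\mbox{for some }p\in\cP_n.
\end{equation}

\medskip

{\it The second perturbation.} Let $e$ be a cyclic vector of $T_{n-1}|P_{n-1}X$ and let $\g=\g_n>0$ be small. Put
$$
\chi_{d+l-1}\df\g^le_l^*\Pi_n,\quad1\le l\le D,\qquad
T_n''\df T_n'+\g\,\chi_{d_n-1}\otimes(e-C_ne).
$$
The functionals $\chi_j$, $j<d_n$, vanish on $\ker P_n$ and separate the points of $P_nX$, so they form a basis of $P_n^*X^*$. The operator $T_n''$ commutes with $P_n$ and equals $A_{n-1}$ on $\ker P_n$. In the basis
\begin{equation}
\label{bas}
e_1,\dots,e_D,~(I-C_n)e,~(I-C_n)T_{n-1}e,\dots,(I-C_n)T_{n-1}^{d-1}e
\end{equation}
of $P_nX$ its matrix is strictly lower triangular, with nonzero entries immediately below the diagonal. In particular, $T_n''|P_nX$ is nilpotent and cyclic. Furthermore,
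\begin{align*}
\chi_iT_n''&=\sum_{j<d}\tau_{ij}\chi_j+\g\chi_i(e)\,\chi_{d_n-1},&&i<d,\\
\chi_{d+l-1}T_n''&=\sum_{1\le r<l}\g^{l-r}e_l^*(T_n'e_r)\,\chi_{d+r-1},&&1\le l\le D.
\end{align*}
We take the coefficients in these formulae as the $\tau_{ij}$, $i,j<d_n$. The old entries are unchanged, and all new entries are $O(\g)$ as $\g\to0$. This defines $A_n$, and $\|A_n-A_{n-1}\|=O(\g)$. Finally, put
$$
T_n\df T_n''+(A_n-A_{n-1})(R_{n+1}+I-P_{n+1}).
$$
By (P2), the two factors in the last term commute, so this term vanishes on $P_nX$ and has range in $\ker P_n$. Thus (T1)--(T3) hold. Moreover,
$$
\|T_n-T_n'\|=O(\g)\qquad\mbox{and}\qquad\|\chi_j\|=O(\g),\quad d_{n-1}\le j<d_n.
$$

Suppose that $v\in P_nX$ and $\Pi_nv\ne0$. Then one of the first $D$ coordinates of $v$ in the basis \eqref{bas} is nonzero, and so $\{q(T_n)v:~q\in z\F[z]\}$ contains $(I-C_n)P_{n-1}X$. By compactness, there is a finite set $\cQ_n\subset z\F[z]$ with the following property: if $v\in P_nX$, $\|v\|\le\|P_n\|$, $\Pi_nv\in\Omega_n$, $u\in P_{n-1}X$, and $\|u\|\le1$, then
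\begin{equation}
\label{Q}
\|q(T_n)v-(u-C_nu)\|<2^{-n}\quad\mbox{for some }q\in\cQ_n.
\end{equation}

\medskip

{\it The choice of parameters.} The choices are made in the order
$$
\e_1,~\cP_1,~\g_1,~\cQ_1,~\e_2,~\cP_2,~\g_2,~\cQ_2,\dots.
$$
Each term of the sequence $T_0,T_1',T_1,T_2',T_2,\dots$ can be made as close to the preceding term as we wish. Hence we can arrange that this sequence converges in norm to an operator $T$ with $\|T\|\le1$, and that for all $n\ge1$,
\begin{align}
\|p(T)-p(T_n')\|&\le2^{-n},&&p\in\cP_n,\label{fp}\\
\big(\|P_n\|+\|\Pi_{n+1}\|\big)\|q(T)-q(T_n)\|&\le2^{-n},&&q\in\cQ_1\cup\dots\cup\cQ_n,\label{fq}\\
\|T^{d_n}\|&\le n^{-d_n}.&&\label{qn}
\end{align}
Indeed, \eqref{fp} holds for all $T$ in a ball centered at $T_n'$ whose radius is known before $\g_n$ is chosen. Likewise, \eqref{fq} and \eqref{qn} hold in a ball centered at $T_n$ whose radius is known before $\e_{n+1}$ is chosen, since $\Pi_{n+1}$ depends only on the data of Lemma \ref{proj} and on $\chi_j$, $j<d_n$.

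We impose one more condition on $\g_n$. Let $M_n\ge1$ be an upper bound for the sum of the moduli of the coefficients of each polynomial in $\cQ_1\cup\dots\cup\cQ_{n-1}$. We require that
\begin{equation}
\label{chi}
M_n\sum_{d_{n-1}\le j<d_n}\|\chi_j\|\big(1+\|V_j\|\big)\le2^{-n}.
\end{equation}
In particular, $\sum_{j\ge0}\|\chi_j\|(1+\|V_j\|)<\infty$.

By \eqref{qn}, $T$ is quasinilpotent.

\medskip

{\it Transitivity.} Suppose that $T$ has a nontrivial closed invariant subspace. Then there are $x\in X$ and $f\in X^*$ such that $\|x\|=\|f\|=1$ and $f(p(T)x)=0$ for all polynomials $p$. By (P4) and (T2), we can fix $k$ with $\chi_k(x)\ne0$. The constants below may depend on $x$ and $k$, but not on $j$, $n$, or $r$.

Put $v_n=\Pi_nx$. If $k<d_{n-1}$, then
\begin{equation}
\label{co}
\f^n_{k,m}(v_n)=\f^n_{k,m}(x)+2^{-n}\chi_k(x),\qquad0\le m\le n.
\end{equation}
Since $\|L\|\le1/4$, we have $|\f^n_{k,n}(x)|\le\const4^{-n}$. Hence there is $n_0\ge1$ such that $k<d_{n-1}$ and $v_n\in\Omega_n$ for all $n\ge n_0$. By \eqref{kill}, \eqref{P}, and \eqref{fp}, every target for $v_n$ lies within $2^{1-n}$ of a vector $p(T)x$. Thus
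\begin{equation}
\label{tar}
|f(w)|\le2^{1-n}\quad\mbox{for every target $w$ for $v_n$},\quad n\ge n_0.
\end{equation}
We use the three kinds of targets in turn.

Targets (a) show that $\|fG_n\|\le2^{1-n}$ for $n\ge n_0$. Given $h\in X$, take $h'$ as in (P3). Then $P_nh=h'+G_n(h-h')$, and so $|f(P_nh)|\le5\|h\|$. Thus the functionals $fP_n$ are uniformly bounded, although the projections $P_n$ need not be. By (P4),
\begin{equation}
\label{wk}
\sup_n\|fP_n\|<\infty\qquad\mbox{and}\qquad\lim_{n\to\infty}f(P_nh)=f(h),\quad h\in X.
\end{equation}

To use targets (b), consider the vectors
$$
h_j\df V_jSW_kx,\qquad\|h_j\|\le\const\|V_j\|,
$$
which do not depend on $n$. We have $\f^n_{i,0}(h_j)=0$ for all $i$, and $\f^n_{i,m}(h_j)=\delta_{ij}\f^n_{k,m-1}(x)$ for $m\ge1$. Therefore, by \eqref{co}, for $n\ge n_0$ and $j<d_{n-1}$,
$$
\sum_{m=1}^n\f^n_{k,m-1}(v_n)\,b^n_{j,m}=R_nh_j+\chi_k(x)\big(c^n_j-2^{-n}b^n_{j,0}\big).
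$$
The left-hand side is a target for $v_n$. Since $R_n=P_n-P_{n-1}-G_n$ and $\|b^n_{j,0}\|\le\|V_j\|$, we obtain
\begin{equation}
\label{tel}
\big|\chi_k(x)f(c^n_j)+f(P_nh_j)-f(P_{n-1}h_j)\big|\le\const2^{-n}\big(1+\|V_j\|\big),
\qquad n\ge n_0,\quad j<d_{n-1}.
\end{equation}
Recall that $c^n_j=0$ if $j\ge d_{n-1}$. It follows from \eqref{wk} and \eqref{tel} that for each $j$ and $r\ge n_0$ the series
$$
\sigma_{j,r}\df\sum_{n>r}f(c^n_j)
$$
converges, and that its partial sums are bounded by $\const(1+\|V_j\|)$. By \eqref{chi} and dominated convergence,
\begin{equation}
\label{sig}
\sum_{n>r}f(C_nh)=\sum_{j\ge0}\sigma_{j,r}\chi_j(h),\quad h\in X,
\qquad\mbox{and}\qquad
\omega_r\df\sum_{j\ge0}|\sigma_{j,r}|\,\|\chi_j\|\to0\quad\mbox{as }r\to\infty.
\end{equation}
In particular, $\|fC_r\|\le\omega_{r-1}+\omega_r$ for $r>n_0$.

Now let $u$ be a unit vector in $\bigcup_nP_nX$, and let $r>n_0$ be so large that $u\in P_{r-1}X$. Apply \eqref{Q} at step $r$ with $v=P_rx$. We get a polynomial $q\in\cQ_r$, and by \eqref{fq} the vector $y\df q(T)x$ satisfies
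\begin{equation}
\label{hd}
\|P_ry-(u-C_ru)\|\le2^{1-r}.
\end{equation}
Since $f(y)=0$ and $Q_n=\Pi_n-C_n$, formulae \eqref{wk} and \eqref{sig} give
\begin{equation}
\label{id}
0=f(P_ry)+\sum_{n>r}f(\Pi_ny)-\sum_{j\ge0}\sigma_{j,r}\chi_j(y).
\end{equation}
Let us estimate the three terms on the right.

By \eqref{hd},
$$
|f(P_ry)-f(u)|\le2^{1-r}+\omega_{r-1}+\omega_r.
$$

Let $n>r$. By \eqref{com} and \eqref{fq}, $\|\Pi_ny-q(T_{n-1})v_n\|\le2^{1-n}$. The vector $q(T_{n-1})v_n$ is a target of kind (c) for $v_n$. Hence, by \eqref{tar},
$$
\sum_{n>r}|f(\Pi_ny)|\le\sum_{n>r}2^{2-n}=2^{2-r}.
$$

Finally, $\chi_j(u-C_ru)=\chi_j(u)$ for $j<d_{r-1}$, while $\chi_j(u-C_ru)=0$ for $d_{r-1}\le j<d_r$ because $u-C_ru\in\ker\Pi_r$. So \eqref{hd} yields $|\chi_j(y)|=|\chi_j(P_ry)|\le2\|\chi_j\|$ for $j<d_r$. For $j\ge d_r$ we use \eqref{chi} and the fact that $\|y\|\le M_n$ for all $n>r$. This gives
$$
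\sum_{j\ge0}|\sigma_{j,r}\chi_j(y)|\le2\omega_r+\const2^{-r}.
$$

Substituting these estimates in \eqref{id}, we find that
$$
|f(u)|\le\const2^{-r}+\omega_{r-1}+3\omega_r.
$$
Letting $r\to\infty$, we get $f(u)=0$. By (P4), $f=0$, which contradicts $\|f\|=1$. $\bl$

\medskip

Observe that $T_n-A_n$ has finite rank and that $A_n$ factors through a finite power of $Y$. Consequently, if the space $Y$ in Theorem \ref{main} is reflexive, then the transitive operator $T$ is weakly compact. For instance, there is a weakly compact quasinilpotent transitive operator on $E\oplus\ell^2$ for every separable Banach space $E$.

\medskip

{\bf Remark.} In Theorem \ref{sq} it is not enough to assume that $X$ is the $n$th power of an infinite-dimensional space, however large $n$ is. Indeed, let $E$ be the complexification of the Argyros--Haydon space \cite{AH}. Every operator $T$ on $E^n$ is a compact perturbation of a scalar matrix, and so $p(T)$ is compact for some nonconstant polynomial $p$. If $p(T)=0$, then $T$ has an eigenvector. Otherwise, $T$ commutes with a nonzero compact operator and has a nontrivial closed invariant subspace by Lomonosov's theorem \cite{L}.

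\end{document}
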